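# Rapid mixing of the Gibbs sampler for Dirichlet process mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Woodard and Rosenthal showed that a collapsed Gibbs sampler with a fixed number of classes can take time exponential in the sample size $n$. We show that the obstruction disappears when the number of classes is unbounded. For data from any finite Gaussian location mixture, in any fixed dimension, the standard Gibbs sampler for a Dirichlet process mixture with compact parameter set mixes in $n^{2+o(1)}$ steps from every starting state. The exponent 2 is optimal, and no separation between components is assumed. A second bound holds for every data set and every bounded positive kernel. It shows that the Woodard–Rosenthal motif sampler, once the number of motifs is unbounded, mixes in polynomial time on every DNA sequence.

## 1. Introduction

### The sampler

Let $\ell_i(\theta)$ be the likelihood of observation $i\in[n]$ under a component with parameter $\theta\in\Theta$. We assume that each $\ell_i$ is positive and bounded. A mixing measure $G$ has likelihood $L(G)=\prod_iG(\ell_i)$, where $G(\ell)=\int\ell\,dG$.

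Give $G$ a Pitman–Yor prior with base probability $H$, concentration $\alpha>0$ and discount $\beta\in[0,1)$. The Dirichlet process is the case $\beta=0$. A partition $\rho$ of $[n]$ with $K=K(\rho)$ blocks has posterior probability

$$\pi(\rho)=\frac{\pi_0(\rho)}{Z}\prod_{B\in\rho}m(B),\qquad m(B)=\int\prod_{i\in B}\ell_i\,dH,$$

$$\pi_0(\rho)=\frac{\prod_{j=0}^{K-1}(\alpha+j\beta)}{(\alpha)_n}\prod_{B\in\rho}(1-\beta)_{|B|-1},$$

where $(a)_b$ is the rising factorial.

The *collapsed Gibbs sampler* picks $i$ uniformly and resamples $\rho$ from $\pi$ given its restriction $\rho_{-i}$ to $[n]\setminus\{i\}$. This is the random-scan form of Neal's Algorithm 3 [20]. Its Dirichlet form is

$$\mathcal E(f)=\frac1n\sum_i\mathbb E_\pi\operatorname{Var}(f\mid\rho_{-i}).$$

Put $t_{\rm rel}=\sup_f\operatorname{Var}_\pi f/\mathcal E(f)$ and $t_{\rm LS}=\sup_f\operatorname{Ent}_\pi(f^2)/\mathcal E(f)$. Let $t_{\rm mix}$ be the number of steps needed to come within $1/4$ of $\pi$ in total variation from the worst starting state. The kernel is nonnegative definite, so standard results [17, Ch. 12], [7, Thm 3.7] give

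$$(t_{\rm rel}-1)\log2\le t_{\rm mix}\le C\min\Big\{t_{\rm rel}\log\frac4{\pi_{\min}},\ t_{\rm LS}\log\log\frac{4}{\pi_{\min}}\Big\}.\tag{1}$$

By Jensen's inequality, $\log(1/\pi_{\min})\le Cn\log n+\sum_i\int\log(\sup\ell_i/\ell_i)\,dH$. We use this without further comment.

### Previous work

Woodard and Rosenthal [26] proved exponentially slow mixing for a one-motif model when the data contain several motifs. They asked for a polynomial-time method. Further lower bounds for a fixed number of classes appear in [24] and [13]. Jonasson [14] proved $n\log n$ mixing for finite-dimensional mean-field chains with a single nondegenerate attractor, and exponentially slow mixing when there are two. Mou et al. [19] obtained polynomial mixing for a special-purpose sampler on the power posterior of a symmetric two-component mixture.

For Dirichlet process mixtures, Petrone, Roberts and Rosenthal [21] proved uniform ergodicity of related Gibbs samplers and left sharper general bounds as an open problem. Ascolani, Manildo and Zanella [3] identified an $n^2$ time scale for finite mixtures through a scaling limit, in the case where the posterior equals the prior. The single-site sampler is widely regarded as prone to trapping, which motivated split–merge moves [12]. I know of no earlier bound on its mixing time that is polynomial in $n$ for informative data.

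### Results

Let $\Theta\subset\mathbb R^d$ be a closed cube. Call a positive smooth density $\varphi$ on $\mathbb R^d$ *regular* if, for every $l$, the envelope

$$\Gamma_l(x)=\max_{|\gamma|\le l}\ \sup_{\theta,\theta'\in\Theta}\frac{|\partial^\gamma\varphi(x-\theta)|}{\varphi(x-\theta')}$$

has finite moments of all orders under each $\varphi(\cdot-z)$, $z\in\Theta$. Gaussian, Student and logistic densities are regular.

**Theorem 1 (the exact exponent).** Let $\beta=0$ and $\ell_i(\theta)=\varphi(x_i-\theta)$ with $\varphi$ regular. Let $H$ have a density bounded above and below by positive constants on $\Theta$. Let the $x_i$ be i.i.d. from $\sum_{j=1}^kp_j\varphi(\cdot-z_j)$, where all $p_j>0$ and the $z_j$ are distinct interior points of $\Theta$. There is $c>0$ such that, for every $\varepsilon>0$, with probability tending to one,

$$c\,\frac{n^2}{\log^2n}\ \le\ t_{\rm rel},\ t_{\rm LS},\ t_{\rm mix}\ \le\ n^{2+\varepsilon}.$$

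**Theorem 2 (arbitrary data).** Take any $\Theta$, $H$, $\alpha$, $\beta$ and likelihoods $\ell_i$. Let $(p_1,\dots,p_k)$ be a probability vector, let $H(A_j)>0$ for $j\le k$, and let $R\ge0$. Suppose that $L(\sum_jp_j\delta_{\theta_j})\ge e^{-R}\sup_GL(G)$ whenever $\theta_j\in A_j$ for all $j$. Then

$$t_{\rm rel}\le4n^3(en)^\alpha e^R\prod_{j=1}^k\frac{2n^3}{(\alpha\wedge1)(1-\beta)H(A_j)}.$$

In the motif model of [26], a sequence over $M$ letters is cut into $n$ words of length $W$. A class is a product distribution on words, and $H$ gives its $W$ columns independent Dirichlet priors. We allow an unbounded number of such classes. One may also keep the distinguished background class of [26], with a $\mathrm{Beta}(\alpha_0,\alpha)$ weight.

**Corollary 3 (motif discovery).** With or without the background class:

* (a) $t_{\rm mix}\le n^C$ for every sequence and every $n\ge2$, where $C$ depends only on $M$, $W$ and the priors.
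* (b) If the words are i.i.d. from a mixture of $k$ product distributions, then almost surely $t_{\rm mix}\le n^{CkW}$ for large $n$. Here $C$ depends only on $M$ and an upper bound for the prior parameters.

Part (b) covers the data for which [26, Thm 3.2] proves an exponential lower bound. Its exponent must grow linearly in $W$ for general data with three classes.

**Proposition 4.** Take $M=2$, $W\ge3$, uniform column priors, $\beta=0$ and no background class. For large $n$ divisible by 6, there are data whose empirical law is a mixture of three product distributions and for which $t_{\rm rel}\ge n^{W/2-C}$, with $C=C(\alpha)$.

**Corollary 5 (conjugate Gaussian model).** Let the location kernel and $H$ be Gaussian on $\mathbb R^d$, and let $D\ge1$. For all data with $|x_i|\le D$,

$$\log t_{\rm mix}\le C(D^2+\log n)^{d+1}.$$

If $d=1$, then $\log t_{\rm mix}\le CD^2(D^2+\log n)$.

Mixing is therefore quasi-polynomial for samples from any sub-Gaussian law, and polynomial for all bounded data on the line.

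**Scope.** Theorem 1 is asymptotic with the model fixed. The sample size at which it applies depends on $d$, $k$ and the true mixture. Corollary 3 uses the aligned words of [26]. It does not address their conjecture about the one-motif sampler.

**Method.** Both theorems exploit the concavity of $\log L$ in $G$, familiar from nonparametric maximum likelihood [18]. Theorem 2 turns this concavity into random canonical paths in the sense of [22]. Theorem 1 moves existing atoms instead of creating precisely located new ones, which removes $k$ and $d$ from the exponent. Its structure follows the Lyapunov method for Poincaré inequalities [4, Ch. 4]. It uses the infinite-dimensional Lebesgue measure of [25] and the Hellinger–Kantorovich geometry, as in [5, 6].

## 2. Proof of Theorem 2

Under the prior, $G=\sum_aw_a\delta_{\theta_a}$, where the $\theta_a$ are i.i.d. from $H$ and independent of the weights. Independent draws from the weights induce a partition with law $\pi_0$. Hence, for a partition $\rho^\circ$ of any $T\subseteq[n]$,

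$$\mathbb E\sum_{(a_i)_{i\in T}\text{ inducing }\rho^\circ}\ \prod_{i\in T}w_{a_i}\ell_i(\theta_{a_i})=\pi_0(\rho^\circ)\prod_{B\in\rho^\circ}m(B).\tag{2}$$

**The path.** Draw $G$ from the posterior, which has density $L/Z$ with respect to the prior. Give the items conditionally independent *old labels* with

$$\mathbb P(a_i=a\mid G)=w_a\ell_i(\theta_a)/G(\ell_i).\tag{3}$$

By (2), the induced partition has law $\pi$.

Independently draw $\theta'_j\sim H(\cdot\mid A_j)$ and put $G'=\sum_jp_j\delta_{\theta'_j}$. Give the items *new labels* by the same rule applied to $G'$. New labels are distinct from old ones.

Let $G_t=(1-t)G+tG'$. Given $G$ and $G'$, item $i$ switches from its old label to its new one at an independent time with distribution function

$$u_i(t)=tG'(\ell_i)/G_t(\ell_i),\qquad 0\le t\le1.$$

This gives a path of $n$ single-item moves from a partition $\rho_0\sim\pi$ to a partition $\rho_1$ independent of $\rho_0$.

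**Congestion.** Describe a state of the path by the partition $\rho^\circ$ of the unswitched items and the sets $S_1,\dots,S_k$ carrying the new labels. Let $s_j=|S_j|$ and $s=\sum_js_j$, and let $\rho$ be the resulting partition of $[n]$.

Concavity gives $L(G_t)\ge\min\{L(G),L(G')\}\ge e^{-R}L(G)$. At time $t$ the labels follow rule (3) for $G_t$. So by (2), the probability $P_t$ of this description at time $t$ satisfies

$$P_t\le\frac{e^R}{Z}\,t^s(1-t)^{n-s}\,\pi_0(\rho^\circ)\prod_j\frac{p_j^{s_j}}{H(A_j)}\prod_{B\in\rho}m(B).$$

If $s=0$ or $s=n$, the description is visited with probability $P_0$ or $P_1$. Otherwise it is entered when one of its $s$ switched items switches. Since $u_i'\le u_i/(t(1-t))$, this has probability at most $s\int_0^1P_t\,dt/(t(1-t))$. Now

$$s\int_0^1t^{s-1}(1-t)^{n-s-1}dt\le n\binom ns^{-1},\qquad\prod_jp_j^{s_j}\le\frac{\prod_js_j!}{s!}.$$

In every case, the probability of a visit is at most

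$$\frac{ne^R}{Z\prod_jH(A_j)}\cdot\frac{(n-s)!\prod_js_j!}{n!}\,\pi_0(\rho^\circ)\prod_{B\in\rho}m(B).$$

Adding a block of size $b$ to a partition of $r$ items with $K$ blocks multiplies $\pi_0$ by

$$\frac{(\alpha+K\beta)(1-\beta)_{b-1}}{(\alpha+r)_b}\ge\frac{\alpha(1-\beta)}{n^2}\,\frac{r!\,b!}{(r+b)!}\prod_{l=r+1}^{r+b}\Big(1+\frac\alpha l\Big)^{-1}.$$

Apply this to each nonempty $S_j$, and use $\prod_{l\le n}(1+\alpha/l)\le(en)^\alpha$. A partition has at most $(2n)^k$ descriptions. Thus the path visits $\rho$ with probability at most $\Xi\,\pi(\rho)$, where $4n^2\Xi$ is the bound in the theorem.

**Conclusion.** The function $f_i=\mathbb E_\pi(f\mid\rho_{-i})$ does not change when item $i$ switches. The states just before and just after that switch each have law at most $\Xi\pi$. By Cauchy–Schwarz,

$$\operatorname{Var}_\pi f\le\mathbb E\big(f(\rho_0)-f(\rho_1)\big)^2\le4n\Xi\sum_i\mathbb E_\pi(f-f_i)^2=4n^2\Xi\,\mathcal E(f).\qquad\square$$

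A background class is one more old label, and gives a distinguished, possibly empty, block. The only change is that $(\alpha+r)_b$ becomes $(\alpha+\alpha_0+r)_b$. The theorem then holds with $(en)^{\alpha+\alpha_0}$ in place of $(en)^\alpha$.

## 3. Consequences of Theorem 2

**Proof of Corollary 3.** Let $g$ be a mixture of product laws $\theta^1,\dots,\theta^k$ with weights $p_j$. Let $\hat g$ be the empirical law of the words. Put

$$A_j=\{\theta:\ \theta\ge(1-1/(nW))\,\theta^j\text{ entrywise}\}.$$

In each column this is a copy of the simplex scaled by $1/(nW)$. Hence $H(A_j)\ge n^{-CW}$ for large $n$, uniformly in $\theta^j$.

Any choice of $\theta_j\in A_j$ gives each word at least $1-1/n$ times its $g$-probability. Also $\sup L\le\prod_i\hat g(x_i)$. We may therefore take $R=n\,\mathrm{KL}(\hat g\|g)+\log4$.

For (a), take $g=\hat g$, a mixture of at most $M^W$ point masses. For (b), take the true law. Then $R=O(\log\log n)$ almost surely, by $\mathrm{KL}\le\chi^2$ and the law of the iterated logarithm. Apply Theorem 2 and (1). $\square$

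**Proof of Corollary 5.** After a linear change of variables, the kernel is standard. Projecting onto the ball $|\theta|\le D$ does not decrease any $\ell_i$, so $L$ has a maximizer $\hat G$ supported in that ball.

We use moment matching, as in [11]. On $|y|\le D^2$, the Taylor polynomial of $e^y$ of degree $C(D^2+\log n)$ has relative error at most $1/(2n)$. By Carathéodory's theorem, some probability measure on the ball with $k\le C(D^2+\log n)^d$ atoms agrees with $\hat G$ on $e^{-|\theta|^2/2}$ times every polynomial of that degree. Its likelihood is at least $L(\hat G)/4$. If $d=1$, then $\hat G$ itself has $k\le CD^2$ atoms, by [27, Thm 1].

Take balls $A_j$ of radius $1/(nD)$ about the atoms. Then $R=O(1)$ and $\log(1/H(A_j))\le C(D^2+\log n)$. Apply Theorem 2 and (1). $\square$

**Proof of Proposition 4.** Take $n/6$ copies of each of the six words whose first three letters are not all equal and whose other letters are all 1. These words form a hexagon in the cube. Each of its two perfect matchings writes the empirical law as a mixture of three product laws.

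Let $n_{B,u}$ count the copies of word $u$ in block $B$. Put

$$Y(\rho)=\sum_B\sum_{\text{edges }uv}\pm\,n_{B,u}n_{B,v},$$

with the sign given by the matching that contains $uv$. Complementing the first three letters swaps the matchings, so $Y$ has a symmetric law. One step changes $Y$ by at most $n$. Using the test function $\operatorname{sign}Y$, it suffices to prove $\pi(|Y|\le n)\le n^{C-W/2}$.

We have $Z\pi(\rho)=q(\rho)\prod_B(|B|+1)^{-(W-3)}$, where $q$ is the unnormalized posterior for $W=3$. By (2), $\sum_\rho q(\rho)\le6^{-n}$. The three-block partition given by a matching has $q\ge n^{-C}6^{-n}$, by Stirling's formula. Hence $Z\ge n^{-C-3(W-3)}6^{-n}$. It follows that the partitions with four blocks of size at least $n^{7/8}$, or with at least $4\log_2n$ blocks, have total probability at most $n^{C-(W-3)/2}$.

In each remaining partition, three blocks contain all but $o(n)$ of the words. These partitions give $e^{o(n)}$ tables $(n_{B,u})$, and each table arises from at most $((n/6)!)^6/\prod n_{B,u}!$ partitions. Use $\pi_0(\rho)\le e^{o(n)}\prod_B|B|!/n!$, and bound $m(B)$ by the maximum of its integrand. The total $q$-weight of a table is then at most

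$$6^{-n}\exp\Big(o(n)-\sum_B|B|I_B\Big),$$

where $I_B$ is the relative entropy of the empirical law in $B$ with respect to the product of its marginals.

Suppose $\sum_B|B|I_B=o(n)$ along a sequence of such tables. A subsequential limit writes the uniform law on the hexagon as a mixture of at most three product laws. Each of these is supported on a vertex or an edge. Their supports therefore form a perfect matching, and $|Y|/n^2\to1/12$.

So $|Y|\le n$ forces $\sum_B|B|I_B\ge cn$, and these partitions have exponentially small probability. $\square$

## 4. Setup for Theorem 1

Fix $\varepsilon\in(0,1/10)$ and put $\lambda=\log n$. Throughout, $n$ is large. Constants $c,C$ may depend on the model and on $\varepsilon$. The implied constant in an exponent $O(\varepsilon)$ depends only on $k$ and $d$.

Let $\mu^*=\sum_jp_j\delta_{z_j}$. Rescale each $\ell_i$ so that $\mu^*(\ell_i)=1$. This does not change the chain.

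### 4.1 The posterior on finite measures

The gamma process is $\mu=\sum_aw_a\delta_{\theta_a}$, where the $(w_a,\theta_a)$ form a Poisson process of intensity $\alpha w^{-1}e^{-w}dw\,H(d\theta)$. Write $|\mu|$ for the total mass. Let $\Lambda$ be the law of $\mu$ multiplied by $e^{|\mu|}$. We use two standard facts.

* **(Λ1)** [9, 25] Partition $\Theta$ into finitely many sets $A_j$ of positive measure. Then $\Lambda$ is a product measure. Each mass $m_j=\mu(A_j)$ has a factor proportional to $m_j^{\alpha H(A_j)-1}dm_j$, and the normalized restrictions are independent Dirichlet processes. In particular, multiplying $\mu|_A$ by $y$ pushes $\Lambda$ forward to $y^{-\alpha H(A)}\Lambda$.
* **(Λ2)** (Mecke's formula [16, Thm 4.4].) Mark an ordered $r$-tuple of distinct atoms, counting the tuple with weight $w_{a_1}\cdots w_{a_r}$. Let $\nu$ be the unmarked part. The resulting measure on marked configurations is $\alpha^r\prod_{l=1}^rdw_l\,H(d\theta_l)\,\Lambda(d\nu)$.

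Define the convex function $U$ and the probability measure $\Pi$ by

$$U(\mu)=n(|\mu|-1)-\sum_i\log\mu(\ell_i),\qquad\Pi(d\mu)\propto\mathbf 1_{\{1/2\le|\mu|\le2\}}\,e^{-U(\mu)}\Lambda(d\mu).$$

With $G=\mu/|\mu|$, we have $U(\mu)=-\log L(G)+n(|\mu|-1-\log|\mu|)$. So under $\Pi$, the measure $G$ has the Dirichlet process posterior law. Drawing labels by (3) gives a joint law of $(\mu,\rho)$ with $\rho\sim\pi$.

The derivative of $U$ at $\mu$ in the direction $\sigma$ is $n\sigma(\psi_\mu)$, where

$$\psi_\mu=1-\frac1n\sum_i\frac{\ell_i}{\mu(\ell_i)}.$$

### 4.2 Estimates on $U$

Let $\|\cdot\|$ be the norm dual to $C^2(\Theta)$. Choose $r_0$ so that the balls $B(z_j,4r_0)$ are disjoint and lie in $\Theta$. Let $\chi_j$ be a smooth cutoff with values in $[0,1]$, equal to 1 on $B(z_j,r_0)$ and supported in $B(z_j,2r_0)$. Put $q(\theta)=\prod_j|\theta-z_j|^2$, which is comparable to $\min_j|\theta-z_j|^2$. For $\mu\ge0$,

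$$\|\mu-\mu^*\|\asymp\mu(q)+\sum_j\Big(|\mu(\chi_j)-p_j|+\big|\mu\big(\chi_j\cdot(\theta-z_j)\big)\big|\Big).\tag{4}$$

The lower bound holds because the test functions are fixed and smooth. For the upper bound, subtract from a test function $g$ its first-order Taylor polynomials at the $z_j$, multiplied by the $\chi_j$. The remainder is at most $C\|g\|_{C^2}\,q$ in absolute value. Related inequalities appear in [10] and are used for posterior contraction in [2].

**Lemma 6.** Let $b=\log\log n$ and $l_0=\lceil3/\varepsilon\rceil$. With probability tending to one, $\Gamma:=\max_i\Gamma_{l_0}(x_i)\le n^{\varepsilon/2}$, and the following hold for all $\mu,\mu'\ge0$ within $4n^{-\varepsilon}$ of $\mu^*$, where $x=\|\mu-\mu^*\|$:

$$cnx^2-b\sqrt n\,x\le U(\mu)\le Cnx^2+b\sqrt n\,x,\tag{5}$$

$$\|\psi_\mu\|_{C^3}\le Cx+b/\sqrt n,\tag{6}$$

$$U(\mu')-U(\mu)\le n(\mu'-\mu)(\psi_\mu)+Cn\|\mu'-\mu\|^2.\tag{7}$$

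*Proof.* The moment assumption gives the bound on $\Gamma$, and also $n^{-1}\sum_i\|\ell_i\|_{C^3}^2\le C$. We have $\mathbb E\,\ell_i(\theta)=1$ for each $\theta$. Computing second moments in a Sobolev space of high order and embedding gives

$$\|\psi_{\mu^*}\|_{C^3}=O_P(n^{-1/2}),\qquad\Big\|\frac1n\sum_i\ell_i\otimes\ell_i-\mathbb E\,\ell_1\otimes\ell_1\Big\|_{C^4(\Theta^2)}=O_P(n^{-1/2}).$$

In the stated region, $|\mu(\ell_i)-1|\le\|\ell_i\|_{C^2}\,x\le1/2$. Taylor expansion now gives (6), (7) and the upper bound in (5). It also gives the lower bound in (5), provided that $\mathbb E\,\sigma(\ell_1)^2\ge c$ for every $\sigma=(\mu-\mu^*)/\|\mu-\mu^*\|$ with $\mu\ge0$.

If this fails, take a sequence of such $\sigma$ with $\mathbb E\,\sigma(\ell_1)^2\to0$ and with a weak-* limit $T\in C^2(\Theta)^*$. Since (4) involves only finitely many test functions, $T\ne0$. Fatou's lemma gives $T*\varphi=0$, so the Fourier transform of $T$ vanishes near the origin. That transform is entire, so $T$ annihilates all polynomials. Hence $T=0$, a contradiction. $\square$

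We work on this event from now on. Put

$$V(\mu)=1+n\|\mu-\mu^*\|^2,\qquad N(\mu)=\sum_a\min(1,nw_a).$$

Since $U$ is convex and $U(\mu^*)=0$, inequality (5) gives

$$U\ge-Cb^2\ \text{ everywhere},\qquad U(\mu)\ge cn^{1-2\varepsilon}\ \text{ if }\|\mu-\mu^*\|\ge n^{-\varepsilon}.\tag{8}$$

On $\{1/2\le|\mu|\le2\}$ we have $V+N\le Cn$ and $U\le Cn\lambda$. Together with (5), the latter gives $U\le n^{3\varepsilon}V$ on that set.

### 4.3 From partitions to measures

Given a function $f$ on partitions, put $F(\mu)=\mathbb E(f\mid\mu)$ and $v(\mu)=\operatorname{Var}(f\mid\mu)$. Rule (3) defines these for every collection of atoms, even if some locations coincide.

The *squared speed* of a path of measures is $\sum_a(\dot w_a^2/w_a+w_a|\dot\theta_a|^2)$. The dual quantity is

$$|\nabla F|^2=\sum_a\Big(w_a(\partial_{w_a}F)^2+w_a^{-1}|\nabla_{\theta_a}F|^2\Big),\qquad\mathcal D=\int|\nabla F|^2d\Pi.$$

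Our paths move finitely many atoms and rescale finitely many groups of atoms. Since $F$ is a ratio of absolutely convergent polynomials in the weights, the chain rule applies along them.

**Lemma 7.** We have $\int v\,d\Pi\le n\,\mathcal E(f)$ and $\mathcal D\le n^{2+2\varepsilon}\mathcal E(f)$.

*Proof.* The labels are independent given $\mu$, and $\rho_{-i}$ is a function of the labels $a_{-i}$. The Efron–Stein inequality gives

$$\int v\,d\Pi\le\sum_i\mathbb E\operatorname{Var}(f\mid\mu,a_{-i})\le\sum_i\mathbb E\operatorname{Var}(f\mid\rho_{-i}).$$

Along a path, $\dot F=\operatorname{Cov}(f,\sum_is_i(a_i)\mid\mu)$, where $s_i(a)=\dot w_a/w_a+\dot\theta_a\cdot\nabla\log\ell_i(\theta_a)$. We have $\mathbb P(a_i=a\mid\mu)\le2\Gamma w_a$ and $|\nabla\log\ell_i|\le C\Gamma$. So the conditional variance of $\sum_is_i(a_i)$ is at most $Cn\Gamma^3$ times the squared speed. Hence $|\nabla F|^2\le n^{1+2\varepsilon}v$. $\square$

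The next proposition is the main estimate. We prove it for $V$ in Section 5 and for $N$ in Section 6.

**Proposition 8.** After a suitable constant is subtracted from $f$,

$$\int(V+N)F^2\,d\Pi\le n^{O(\varepsilon)}\mathcal D.$$

## 5. Proof of Proposition 8: the weight $V$

### 5.1 Three tools

**Routes.** A *route* from a set $S$ assigns to each $\mu\in S$ a random path $(\mu_s)_{0\le s\le1}$ in $\{1/2\le|\mu|\le2\}$ with $\mu_0=\mu$. Let $\Pi_s$ be the image of $\Pi|_S$ at time $s$. The *cost* of the route is its maximal squared speed times $\sup_s\|d\Pi_s/d\Pi\|_\infty$. By Cauchy–Schwarz,

$$\int_SF^2d\Pi\le2\,\mathrm{cost}\cdot\mathcal D+2\int F^2d\Pi_1.\tag{9}$$

Call $S$ *drained* if $V\le V_S$ on $S$ for some number $V_S$, and $S$ has a route of cost at most $n^{O(\varepsilon)}/V_S$ with $\Pi_1\le\lambda^{-2}(V/V_S)\,\Pi$. In that case

$$\int_SVF^2d\Pi\le n^{O(\varepsilon)}\mathcal D+2\lambda^{-2}\int VF^2d\Pi.\tag{10}$$

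**Marked moves.** Suppose we mark a bounded number $r$ of distinct atoms. The tuple is chosen, with probability proportional to the product of its weights, from an admissible family of total weight at least $c$. Suppose that the move up to time $s$ is an injective map of marked configurations which

* pushes $\prod_ldw_l\,d\theta_l\,\Lambda(d\nu)$, restricted to admissible configurations, forward to at most $J$ times the unrestricted measure, and
* increases $U$ by at most $u\in\mathbb R$.

Then

$$\Pi_s\le CJe^u\,\Pi.\tag{11}$$

This follows from (Λ2) and the bounds on the density of $H$, because forgetting the marks costs a factor of at most $|\mu|^r\le2^r$.

**Dilations.** Take two atoms $(w,\theta)$ and $(w',\theta')$. Put $\omega=ww'/(w+w')$ and $u=\theta-\theta'$. *Dilating by $\gamma\ge0$* keeps their weights and barycentre fixed and makes their separation $\gamma u$. The value $\gamma=0$ merges them. The Jacobian is $\gamma^d$ and the squared speed is $\omega\dot\gamma^2|u|^2$.

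For smooth $g$, the derivative of $\mu(g)$ in $\gamma$ is $\omega u\cdot(\nabla g(\theta_\gamma)-\nabla g(\theta'_\gamma))$. So dilating by $\gamma$ changes $\mu(g)$ by

$$\tfrac12\,\omega(\gamma^2-1)\,u^{\mathsf T}\,\overline{\nabla^2g}\;u,\tag{12}$$

where $\overline{\nabla^2g}$ is an average of Hessians over the segments involved.

### 5.2 Far configurations

Put $h_1=\lambda^{1/4}n^{-1/2}$. Let $h_0$ be the number of the form $2^lh_1$ in $[n^{-\varepsilon},2n^{-\varepsilon})$. We show that $S=\{\|\mu-\mu^*\|>h_0\}$ is drained, with $V_S=Cn$.

Let $\zeta=n^{-2\varepsilon}$ and $A_j=B(z_j,\zeta)$. Draw independent $\xi_j$ uniformly from $[p_j,p_j+\zeta]$, and put

$$\mu'=\sum_j\xi_j\,\frac{\mu|_{A_j}}{\mu(A_j)},\qquad\mu_s=(1-t)\mu+t\mu',\qquad t=s^2n^{3\varepsilon-1}.$$

Since $\mu_s(A_j)\ge tp_j$, the squared speed is at most $Cn^{3\varepsilon-1}$. Since $\|\mu'-\mu^*\|\le C\zeta$, inequality (5) gives $U(\mu')\le Cn^{1-4\varepsilon}$. By convexity and (8),

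$$U(\mu_s)\le U(\mu)-ctn^{1-2\varepsilon}.$$

In the coordinates of (Λ1), only the masses change. Rescaling the mass outside $\bigcup_jA_j$ costs a bounded factor.

Put $a=\alpha H(A_j)\in[c\zeta^d,1]$. The random map $m\mapsto(1-t)m+t\xi_j$ sends $m^{a-1}dm$ to a measure with a density. At $y\ge4t$ this density is at most $4y^{a-1}$. At $y<4t$ it is at most

$$\frac2{t\zeta}\int_0^yx^{a-1}dx\le\frac{8y^{a-1}}{a\zeta}.$$

Thus $\Pi_s\le C\zeta^{-k(d+1)}\exp(-cs^2n^\varepsilon)\,\Pi$, and $S$ is drained.

### 5.3 Shells and light atoms

Divide the remaining configurations into the *shells* $\{h/2<\|\mu-\mu^*\|\le h\}$, for $h=2h_1,4h_1,\dots,h_0$, and the *core* $\{\|\mu-\mu^*\|\le h_1\}$. For the core we set $h=h_1$. In each of these $O(\lambda)$ regions put

$$\Delta=nh^2\ge\lambda^{1/2},\qquad\tau=\frac1{\lambda^7\Delta},\qquad t_1=\frac{\lambda^{1/4}}\Delta=o(1).$$

To drain a subset of a region, it suffices to find a route with

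$$\mathrm{cost}\le\lambda^{O(1)}/\Delta,\qquad\Pi_1\le C\lambda^{-3}\Pi,\qquad\|\mu_s-\mu\|=o(h).\tag{13}$$

Indeed, take $V_S=2\Delta$. At the endpoint, $V/V_S\ge c$ for a shell and $V/V_S\ge\lambda^{-1/2}/2$ for the core.

By (6), $\|\psi_\mu\|_{C^3}\le Ch$. In a shell, (5) and convexity give a constant $c_0>0$ with

$$(\mu^*-\mu)(\psi_\mu)\le-U(\mu)/n\le-c_0h^2.\tag{14}$$

Set $\eta=c_0/(2k)$. Below we choose a large constant $A$ and then a small constant $\delta\le A^{-2}$. The constant $C_1$ does not depend on $A$ or $\delta$.

Let $I_j=B(z_j,A\sqrt h)$. By (4) and Markov's inequality applied to $q$,

$$|\mu(I_j)-p_j|\le\frac{C_1}{A^2},\qquad\Big|\int_{I_j}(\theta-z_j)\,d\mu\Big|\le\frac{C_1\sqrt h}A.\tag{15}$$

Call an atom *light* if its weight is below $\tau$, and *heavy* otherwise.

**Claim.** For each region and each $j$, the configurations whose light atoms in $I_j$ have total mass at least $\delta$ form a drained set.

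*Proof.* Mark two such atoms. The admissible pairs have total weight at least $\delta(\delta-\tau)$. Dilate the pair, with $\gamma$ increasing linearly from 1 to $\lambda^3$.

By (12), $\|\mu_s-\mu\|\le C\tau\lambda^6h=Ch/(\lambda\Delta)$. By (7), $U$ increases by at most $C/\lambda$. The squared speed is at most $1/\Delta$. Now (11), with $J=\gamma^{-d}$, gives (13). $\square$

In the rest of Section 5, the light mass in every $I_j$ is below $\delta$. For large $A$, the heavy mass in $I_j$ is then at least $p_j/2$.

### 5.4 Shells with heavy atoms

Fix $\mu$ in a shell. Define the quadratic form

$$Q_j(u)=\frac{u^{\mathsf T}\nabla^2\psi_\mu(z_j)\,u}{2h^2}.$$

Pick a heavy atom of $I_j$ with probability proportional to its weight, and let $X$ be its location minus $z_j$. Let $X'$ be an independent copy of $X$. Using (15) and enlarging $C_1$,

$$|Q_j(u)|\le C_1|u|^2/h,\qquad|X|\le A\sqrt h,\qquad|\mathbb EX|\le C_1\sqrt h/A.$$

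We claim that, for each $j$, at least one of the following holds:

$$\text{(i)}\ \ \mathbb P\big(Q_j(X)\ge-\eta\big)\ge\delta,\qquad\qquad\text{(ii)}\ \ \mathbb P\big(Q_j(X-X')\le-\eta\big)\ge\delta.$$

If (i) fails, then

$$\mathbb EQ_j(X-X')=2\,\mathbb EQ_j(X)-2Q_j(\mathbb EX)\le-2(1-\delta)\eta+2\delta C_1A^2+2C_1^3/A^2.$$

If (ii) fails, then $\mathbb EQ_j(X-X')\ge-\eta-4\delta C_1A^2$. Choose $A$ large and then $\delta$ small so that these bounds are incompatible. This proves the claim.

**Case 1: (ii) holds for some $j$.** Mark two heavy atoms of $I_j$ whose separation $u$ satisfies $Q_j(u)\le-\eta$. They are necessarily distinct. Dilate them, with $\gamma$ linear in $s$, until $t=\omega(\gamma^2-1)$ reaches $t_1$.

Since $\omega\ge\tau/2$, we have $\gamma^2\le\lambda^8$, so both atoms stay within $o(1)$ of $z_j$. By (12) and the $C^3$ bound on $\psi_\mu$,

$$\|\mu_s-\mu\|\le Cth,\qquad(\mu_s-\mu)(\psi_\mu)=th^2\big(Q_j(u)+o(1)\big).$$

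So (7) gives $U(\mu_s)-U(\mu)\le-\eta t\Delta/2$.

The factor $\gamma$ depends only on $s$ and the two weights. The move is therefore injective, with $J\le1$. Its squared speed is at most $t_1|u|^2$. By (11), $\Pi_s\le C\Pi$ and $\Pi_1\le C\exp(-\eta\lambda^{1/4}/2)\,\Pi$. Hence (13) holds.

**Case 2: (i) holds for every $j$.** In each $I_j$, mark a heavy atom $(w_j,\theta_j)$ with $Q_j(\theta_j-z_j)\ge-\eta$. Let $t=st_1$. Form $(1-t)\mu+t\mu^*$, and merge each new atom $tp_j\delta_{z_j}$ into the corresponding marked atom. Explicitly, $\nu$ becomes $(1-t)\nu$, and

$$w_j'=(1-t)w_j+tp_j,\qquad\theta_j'-z_j=\frac{(1-t)w_j}{w_j'}(\theta_j-z_j).$$

This map is injective. Each marked atom has Jacobian at least $c\,(\tau/(\tau+t_1))^d$. With (Λ1), this gives $J\le C\lambda^{8dk}$. The squared speed is at most $Ct_1^2/\tau\le\lambda^8/\Delta$.

Each merger has $\omega\le t$. By (14), and by (12) with $\gamma=0$,

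$$\|\mu_s-\mu\|\le Cth,\qquad(\mu_s-\mu)(\psi_\mu)\le-c_0th^2+kth^2\big(\eta+o(1)\big).$$

So (7) gives $U(\mu_s)-U(\mu)\le-c_0t\Delta/4$. By (11), $\Pi_s\le C\lambda^{8dk}\exp(-c_0s\lambda^{1/4}/4)\,\Pi$. Again (13) holds.

### 5.5 The rest of the core

Everything is now covered by $O(\lambda)$ drained sets, except the set $S_0$ of core configurations with light mass below $\delta$ in each $I_j$.

Choose a fixed radius $r_1\le r_0$ such that the balls $O_j=B(z_j,r_1)$ satisfy $\alpha H(\bigcup_jO_j)\le\varepsilon$. Mark one heavy atom in each $I_j$. Multiply the unmarked atoms in $\bigcup_jO_j$ by $y^2$, with $y$ decreasing linearly from 1 to $n^{-1/4}$. Let the marked atoms absorb the lost mass and first moment:

$$w_j'=w_j+(1-y^2)\nu(O_j),\qquad w_j'\theta_j'=w_j\theta_j+(1-y^2)\int_{O_j}\theta\,d\nu.$$

The map is injective. Given $\nu$, each marked atom has Jacobian $(w_j/w_j')^d\ge(\tau/2)^d$. By (Λ1), $J\le n^\varepsilon\lambda^{O(1)}$. The squared speed is at most $C/\tau=\lambda^{O(1)}$.

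In each $O_j$, the mass and first moment are unchanged. The second moment about $z_j$ does not increase, by Jensen's inequality. By (4) and (5), $\|\mu_s-\mu^*\|\le Ch_1$ and $|U(\mu_s)|\le C\sqrt\lambda$ throughout. So the cost and the density of $\Pi_1$ are both at most $n^{O(\varepsilon)}$.

At the end, the unmarked mass is at most $2n^{-1/2}+Ch_1$. By (4), the endpoint lies in

$$\Omega=\Big\{\sum_{j=1}^kw_j\delta_{\theta_j}+\nu:\ |w_j-p_j|\le\kappa,\ |\theta_j-z_j|_\infty\le\kappa,\ |\nu|\le\kappa\Big\},\qquad\kappa=Ch_1.$$

Therefore (9) gives

$$\int_{S_0}VF^2d\Pi\le n^{O(\varepsilon)}\Big(\mathcal D+\int_\Omega F^2d\Pi\Big).\tag{16}$$

Let $\mathsf Q$ be the following product law on $\Omega$. The $w_j$ and $\theta_j$ are uniform, and $\nu=mD$. Here $m$ has density proportional to $m^{\alpha-1}$ on $[0,\kappa]$, and $D$ is a Dirichlet process with parameter $\alpha H$. We claim that

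$$\operatorname{Var}_{\mathsf Q}F\le C\int|\nabla F|^2d\mathsf Q.\tag{17}$$

By tensorization, it suffices to treat each factor. The uniform factors satisfy the Poincaré inequality for an interval, and the $w_j$ are of order one. For the factor $m$,

$$\operatorname{Var}g(m)\le\mathbb E\big(g(m)-g(\kappa)\big)^2\le\kappa\,\mathbb E\int_m^\kappa g'(y)^2dy=\frac\kappa\alpha\,\mathbb E\big[m\,g'(m)^2\big],$$

and $m(\partial_mF)^2\le|\nabla F|^2$ by Cauchy–Schwarz.

For the factor $D$, with weights $D_a$, we use Stannat's inequality [23]:

$$\operatorname{Var}g(D)\le\alpha^{-1}\,\mathbb E\sum_aD_a(\partial_ag)^2.$$

Here is a proof that covers our functions. Assume $\mathbb Eg=0$, and put $\Phi(\mu)=|\mu|\,g(\mu/|\mu|)$ for a gamma process $\mu$. The Poisson Poincaré inequality [16, Thm 18.7], then Cauchy–Schwarz and Mecke's formula, give

$$\operatorname{Var}\Phi\le\mathbb E\iint\big(\Phi(\mu+w\delta_\theta)-\Phi(\mu)\big)^2\,\frac{\alpha e^{-w}}w\,dw\,H(d\theta)\le\mathbb E\sum_aw_a(\partial_{w_a}\Phi)^2.$$

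The left side equals $\alpha(\alpha+1)\mathbb Eg^2$. Since $\partial_{w_a}\Phi=g+\partial_ag-\sum_{a'}D_{a'}\partial_{a'}g$, the right side is at most $\alpha\,\mathbb Eg^2+\alpha\,\mathbb E\sum_aD_a(\partial_ag)^2$. This proves Stannat's inequality. When $g$ is $F$ viewed as a function of $D$, we have $\sum_aD_a(\partial_ag)^2\le m|\nabla F|^2$. Thus (17) holds.

Now subtract a constant from $f$ so that $\mathsf Q(F)=0$. On $\Omega$, the $k$ large atoms are uniquely identified and $|U|\le C\sqrt\lambda$. By (Λ1) and (Λ2), the density of $\Pi|_\Omega$ with respect to $\mathsf Q$ varies by a factor of at most $e^{C\sqrt\lambda}$. So (17) gives $\int_\Omega F^2d\Pi\le n^\varepsilon\mathcal D$.

Sum (10) over the drained sets and add (16):

$$\int VF^2d\Pi\le n^{O(\varepsilon)}\mathcal D+O(\lambda^{-1})\int VF^2d\Pi.$$

The integral is finite, so

$$\int VF^2d\Pi\le n^{O(\varepsilon)}\mathcal D.\tag{18}$$

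## 6. Proof of Proposition 8: the weight $N$

When there are many atoms, one of them can be deleted almost without changing the likelihood. We now make this quantitative.

Partition $\Theta$ into $O(n^{\varepsilon d})$ cubes of side at most $n^{-\varepsilon}$. For a cube $\mathsf C$ and a scale $y\in\{2^l/n:l\ge0\}$, let $\mathsf m(\mathsf C,y)$ be the total mass of the atoms in $\mathsf C$ of weight at most $y$. Put

$$X(\mu)=\max_{\mathsf C,y}\ \mathsf m(\mathsf C,y)/y.$$

Grouping the atoms by cube and scale gives $N\le Cn^{\varepsilon d}\lambda X$.

Let $r$ be one more than the dimension of the space of polynomials of degree below $l_0$. The set $\{X<4r\}$ is handled by (18). Divide the rest into $n^{O(\varepsilon)}$ classes $S$, according to a maximizing pair $(\mathsf C,y)$ and the power of two $x\ge2r$ with $x\le X<2x$. On such a class, $y\le1$ and $\mathsf m(\mathsf C,2y)\le4xy$.

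Mark $r$ distinct atoms in $\mathsf C$ of weight at most $y$, with probability proportional to the product of their weights. The admissible tuples have total weight at least $(xy-ry)^r\ge(xy/2)^r$.

Choose a nonzero vector $e\in\mathbb R^r$, measurably in the marked locations alone, such that $\sum_le_l\delta_{\theta_l}$ annihilates all polynomials of degree below $l_0$. Normalize it so that $\max_l|e_l|=1$ and $\min_le_l=-1$. Change the marked weights to $w_l+te_l$ until one of them vanishes. This happens at a time $t^*\le y$. Call the resulting measure $\mu^\dagger$.

Along this path the marked weights stay at most $2y$, and both $|\mu|$ and $\mathsf m(\mathsf C,2y)$ are constant. By Taylor's theorem, each $\mu(\ell_i)$ changes by at most $C\Gamma n^{-3}$. Since $\mu(\ell_i)\ge1/(2\Gamma)$, the function $U$ changes by at most 1.

**The increment.** By Cauchy–Schwarz,

$$\big(F(\mu)-F(\mu^\dagger)\big)^2\le ry\int_0^{t^*}\sum_l(\partial_{w_l}F)^2\,dt.$$

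For fixed $t$, the move is a translation of the marked weights, so it preserves the measure in (Λ2). On forgetting the marks, the $l$-th term is at most $\sum_aw_a(\partial_{w_a}F)^2$ times the total weight of the other marks. That weight is at most $(4xy)^{r-1}$. Hence

$$\int_S\mathbb E\big(F(\mu)-F(\mu^\dagger)\big)^2d\Pi\le Cy^2\,\frac{(4xy)^{r-1}}{(xy/2)^r}\,\mathcal D\le\frac Cx\,\mathcal D.$$

**The endpoint.** Suppose the $l$-th weight vanishes first. Change variables from the $r$ initial weights to $t^*$ and the other $r-1$ final weights. The Jacobian factor is $|e_l|\le1$. Integrate out $t^*\in[0,y]$ and $\theta_l$, and forget the remaining marks. The image of $\Pi|_S$ under $\mu\mapsto\mu^\dagger$ is then at most

$$Cy\,\frac{(4xy)^{r-1}}{(xy/2)^r}\,\Pi\le\frac Cx\,\Pi.$$

The two estimates give $x\int_SF^2d\Pi\le C\mathcal D+C\int F^2d\Pi$. Summing over the classes and using (18) gives $\int NF^2d\Pi\le n^{O(\varepsilon)}\mathcal D$. This completes the proof of Proposition 8. $\square$

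## 7. Proof of Theorem 1

### Upper bounds

Centre $f$ as in Proposition 8. We have $\mathbb E(f^2\mid\mu)=F^2+v$ and $V+N\le Cn$. So Proposition 8 and Lemma 7 give

$$\mathbb E\big[f^2(V+N)\big]\le n^{2+O(\varepsilon)}\mathcal E(f).\tag{19}$$

Since $V\ge1$, this already bounds $t_{\rm rel}$.

To bound $t_{\rm LS}$, put $\mathcal H=\mathbb E\operatorname{Ent}(f^2\mid\mu)$. The chain rule for entropy and the convexity of $x\log x$ give

$$\operatorname{Ent}_\pi(f^2)=\mathcal H+\operatorname{Ent}_\Pi\big(\mathbb E(f^2\mid\mu)\big)\le\mathcal H+\mathbb E\Big[f^2\log\frac{\mathbb P(\rho\mid\mu)}{\pi(\rho)}\Big].\tag{20}$$

We need three estimates.

**(a) $\mathcal H\le Cn\lambda\,\mathcal E(f)$.** Tensorization of entropy gives $\mathcal H\le\sum_i\mathbb E\operatorname{Ent}(f^2\mid\rho_{-i})$, exactly as for the variance in Lemma 7. Each Gibbs conditional probability is at least $(\alpha\wedge1)/((n+\alpha)\Gamma)\ge n^{-2}$. On a finite probability space with smallest mass $p_*$, one has $\operatorname{Ent}(f^2)\le C\log(e/p_*)\operatorname{Var}f$ [7, Thm A.1]. This proves (a).

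**(b) $\mathbb P(\rho\mid\mu)/\pi(\rho)\le n^{CK}e^{U(\mu)}$.** For each block $B$, the function $\sum_{i\in B}\log\ell_i$ is $n^2$-Lipschitz. Hence $\sup\prod_{i\in B}\ell_i\le n^Cm(B)$.

By exchangeability, independent draws from the weights of $G=\mu/|\mu|$ induce a given partition $\rho$ with probability at most $K!\prod_B|B|!/n!$. This is at most $n^{CK}\pi_0(\rho)$.

So (3) gives $\mathbb P(\rho\mid\mu)\le n^{CK}\pi(\rho)Z/L(G)$. Finally, $L(G)\ge e^{-U(\mu)}$, and $Z\le\sup L\le n$ by (8). This proves (b).

**(c) $\mathbb E[f^2K]\le\mathcal H+n^\varepsilon\,\mathbb E[f^2N]$.** The number of blocks is at most the number of atoms heavier than $1/n$, plus the number of items assigned to the other atoms. Given $\mu$, the second number is a sum of independent indicators with mean at most $2\Gamma N$. Hence $\log\mathbb E(e^K\mid\mu)\le n^\varepsilon N$. The variational inequality for entropy, applied conditionally on $\mu$, proves (c).

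Insert (a), (b), (c) and $U\le n^{3\varepsilon}V$ into (20), and use (19). This gives $\operatorname{Ent}_\pi(f^2)\le n^{2+O(\varepsilon)}\mathcal E(f)$ for the centred function.

Rothaus's lemma [4, Lemma 5.1.4] states that $\operatorname{Ent}((f+c)^2)\le\operatorname{Ent}(f^2)+2\,\mathbb Ef^2$ for every constant $c$. With (19), it removes the centring. Thus $t_{\rm LS}\le n^{2+O(\varepsilon)}$, and (1) gives the same bound for $t_{\rm mix}$. Since $\varepsilon$ is arbitrary, the upper bounds follow.

### Lower bounds

For $r\in\{1,2\}$, let $E_r$ be the following set of configurations. For each $j$, there are $r$ atoms within $1/n$ of $z_j$, each with weight within $1/n$ of $p_j/r$. All other atoms have total mass at most $1/n$.

By (Λ1) and (Λ2), $\Lambda(E_r)\ge n^{-C}$. By (5), $U\le1$ on $E_r$. By (8), the normalizing constant of $\Pi$ is at most $n$. Hence $\Pi(E_r)\ge n^{-C}$.

Given $\mu\in E_r$, the number of items assigned to atom $a$ is a sum of independent indicators. Its mean is $nw_a(1-\psi_\mu(\theta_a))=(1+o(1))\,nw_a$. Let $Y$ be the size of the largest block, and let $p=\max_jp_j$. Chebyshev's inequality gives

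$$\pi(Y\ge0.9pn)\ge n^{-C},\qquad\pi(Y\le0.6pn)\ge n^{-C}.$$

One step changes $Y$ by at most 1. We finish with the argument of Alon and Milman [1]. For a suitable sign, $Y'=\pm(Y-\operatorname{median}Y)$ satisfies $\pi(Y'>0)\le1/2$ and $\pi(Y'>0.1pn)\ge n^{-C}$.

Put $\delta_n=cn/\log n$ and $u_j=\pi(Y'>j\delta_n)$. If $c$ is small enough, some $j\ge0$ has $u_{j+1}\ge u_j/2>0$. The function

$$f=\min\{1,\ (Y'-j\delta_n)_+/\delta_n\}$$

has $\operatorname{Var}_\pi f\ge u_j/4$ and $\mathcal E(f)\le u_j/\delta_n^2$. So $t_{\rm rel}\ge\delta_n^2/4$. The other two lower bounds follow from (1) and the standard inequality $t_{\rm LS}\ge2t_{\rm rel}$. $\square$
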